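\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\tF}{\widetilde{\mathcal{F}}}
\newcommand{\hF}{\widehat{\mathcal{F}}}

\begin{document}

\title[Recollement and Almost Commuting Matrices]{Recollement and the Optimal Exponent for Almost Commuting Matrices in the Rank Metric}
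\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper compares two ways of measuring how far a pair $(X,Y)$ of $n\times n$ matrices is from commuting: $(a)$ the rank $r$ of the commutator $[X,Y]$; and $(b)$ the least total rank $d$ of a perturbation that makes the pair commute. One always has $r\le 2d$. Bounding $d/n$ in terms of $r/n$ is the Halmos problem for the rank metric. We show that the optimal exponent in this problem is $1/3$. Over any algebraically closed field,
$$
d/n\ \le\ C\,(r/n)^{1/3}\log(2n/r)\ ,
$$
and there are pairs with $d/n\ge c\,(r/n)^{1/3}$, where $C,c>0$ are absolute constants. The same holds for invertible matrices, that is, for the group $\mathbb{Z}^2$. We do not decide whether the logarithm is needed.

We start from an idea of Berest, Chalykh and Eshmatov \cite{BCE}. Matrices that satisfy a relation up to an error of small rank form a true module over a framed preprojective algebra, and recollement turns this into a module over the algebra defined by the relation. In \cite{BCE} the outcome is an ideal of the Weyl algebra. Here it is a complex of sheaves on the plane. We restrict this complex to a suitable curve, in general nonreduced, and then remove the components of the curve one at a time. The last section gives the pairs that make the exponent optimal.

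For Hermitian matrices and the operator norm, the Halmos problem was solved by Lin \cite{L}, and the optimal exponent is $1/2$ by \cite{KS}; for the Hilbert--Schmidt norm see \cite{BK}. For permutations it was solved in \cite{AP}, with a polynomial rate in \cite{BM}. The closest earlier result is due to Elek and Grabowski \cite{EG}. They proved that $d/n$ tends to zero with $r/n$ when each matrix is unitary or Hermitian (for any fixed number of matrices), and they raised the question of arbitrary invertible matrices. That question is recorded as open in \cite[Section~1.1]{BBG}. Our theorems answer it for pairs and determine the exponent, which turns out to differ from that for the operator norm. The tilings in Section~\ref{main} follow the strategy of \cite{EG}, which goes back to \cite{OW}, with a lemma of Amitsur taking the place of orthogonality.

\section{The Rank Metric and Recollement}

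\subsection{The rank distance}
Let $k$ be an algebraically closed field, $A=k[x,y]$, and $\PP^2=\operatorname{Proj}k[x,y,z]$. We write $A_{\le a}$ for the polynomials of degree at most $a$. All constants implied by $O(\cdot)$ are absolute. For $X,Y\in\operatorname{End}(V)$, where $\dim V=n$, put
$$
d(X,Y):=\min\{\rk(X-X')+\rk(Y-Y')\ :\ [X',Y']=0\}\ .
$$
We treat two cases at once. In the first, the matrices are arbitrary and $\UU:=\mathbb{A}^2$. In the second, all pairs, including $(X',Y')$, are required to be invertible, and $\UU:=(k^*)^2$. In both cases $H:=\PP^2\setminus\UU$.

\subsection{Framed preprojective algebras}
Suppose that $\rk[X,Y]\le r$, and write $[X,Y]=IJ$ with $I:k^r\to V$ and $J:V\to k^r$. Consider the quiver with vertices $0$ and $\infty$, a loop at $0$, and $r$ arrows from $\infty$ to $0$. Let $\Pi$ be its preprojective algebra, of weight zero in the sense of \cite{CBH}. Since $\operatorname{Tr}JI=0$, the maps $X,Y,I,J$ make $L=V\oplus k$ a $\Pi$-module. We have $\Pi/\langle e_\infty\rangle=A$, so the recollement at $e_\infty$ includes the functor $i^*=A\otimes_\Pi-$.

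For $r=1$ and nonzero weight, it is $\mathbf{L}_1i^*$ that produces the ideals in \cite{BCE}. Our algebra $A$ has finite-dimensional modules, so we keep the whole of $\mathbf{L}i^*L$. Applying $i^*$ to the standard resolution of $L$ gives the restriction to $\mathbb{A}^2$ of the familiar monad (cf. \cite[Chapter~2]{N})
$$
\VV:\quad V\otimes\OO(-2)\xrightarrow{\ \alpha\ }(V\oplus V\oplus k^r)\otimes\OO(-1)\xrightarrow{\ \beta\ }V\otimes\OO\ ,
$$
placed in degrees $-2,-1,0$. Here $\alpha=(zX-x,\,zY-y,\,zJ)^{T}$ and $\beta=(zY-y,\,x-zX,\,zI)$. Only this explicit form is needed below.

For $f\in A$ and $v\in V$ we write $fv$ for $f(X,Y)v$, with monomials ordered as $X^aY^b$. Put
$$
K_j:=\{v\in V\ :\ JX^aY^bv=0\ \text{ whenever }a+b<j\}\ .
$$
This subspace has codimension at most $rj(j+1)/2$.

\begin{lemma}\label{monad}
$(a)$ If $v\in K_j$ and $\deg f+\deg g\le j$, then $fv\in K_{j-\deg f}$ and $g(fv)=(gf)v$.

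$(b)$ Let $p\in A$ be nonzero of degree $e$, and let $D\subset\PP^2$ be the curve it defines. There is a coherent $\OO_D$-module $\GG$, locally free of rank $r$ outside a finite subset of $\UU$, such that
$$
\Gamma(\GG(-j))=\{v\in K_j\ :\ pv=0\}\quad\text{for } j\ge e\ .
$$
Under these identifications $x,y,z$ act as $X,Y,1$.
\end{lemma}

\begin{proof}
$(a)$ We have $[X^a,Y]=\sum_iX^iIJX^{a-1-i}$. Hence $YX^aY^bv=X^aY^{b+1}v$ for $v\in K_j$ and $a+b\le j$, and both assertions follow.

$(b)$ Let $j\ge0$. The terms of $\VV(-1-j)$ have cohomology in degree $2$ only. So $\mathbb{H}^{-1}(\VV(-1-j))=0$, and $\mathbb{H}^0(\VV(-1-j))$ is the space of linear maps $\phi$ from forms of degree $j$ to $V$ satisfying
$$
\phi(xf)=X\phi(zf)\ ,\quad \phi(yf)=Y\phi(zf)\ ,\quad J\phi(zf)=0\ .
$$
By $(a)$, the map $\phi\mapsto\phi(z^j)$ identifies this space with $K_j$, and $x,y,z$ act as $X,Y,1$.

The maps $\alpha$ and $\beta$ have full rank outside the finite set $\operatorname{Spec}X\times\operatorname{Spec}Y\subset\UU$. Thus $\GG:=\mathcal{H}^{-1}(\VV(e-1)|_D)$ is locally free of rank $r$ outside this set. Since $\OO_D$ has no embedded points, $\alpha|_D$ is injective. Therefore $\Gamma(\GG(-j))=\mathbb{H}^{-1}(\VV(e-1-j)|_D)$. For $j\ge e$, the long exact sequence for multiplication by $p$ identifies this group with the kernel of $p:K_j\to K_{j-e}$.
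\end{proof}

\subsection{Kronecker modules}
We need one distance that applies to both matrices and sheaves. A \emph{Kronecker module} $\mathbf M$ is a pair of finite-dimensional spaces with three linear maps $x,y,z:M_{-1}\to M_0$. A \emph{compression} of $\mathbf M$ is obtained by restricting to a subspace of $M_{-1}$ and dividing by a subspace of $M_0$. Its \emph{index} is the codimension of the first subspace plus the dimension of the second. Let $\rho(\mathbf M,\mathbf M')$ be the least sum of indices of isomorphic compressions of $\mathbf M$ and $\mathbf M'$.

Two compressions of one module, of indices $e$ and $e'$, have a common compression of index at most $e'$ in the first and at most $e$ in the second. So $\rho$ satisfies the triangle inequality. It is also subadditive on direct sums. For a morphism $f:\mathbf M\to\mathbf M'$, a choice of complements gives
\begin{equation}\label{morph}
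\rho(\mathbf M,\mathbf M')\le\dim\Ker f+\dim\Coker f\ ,
\end{equation}
where dimensions are summed over both components.

A pair of matrices defines the module $\kappa(X,Y):=(V,V;X,Y,1)$. Let $\delta(\mathbf M)$ be the $\rho$-distance from $\mathbf M$ to the modules of commuting pairs of all sizes. A coherent sheaf $\FF$ on $\PP^2$ defines $\kappa(\FF):=(\Gamma(\FF(-1)),\Gamma(\FF))$, and we apply $\rho$ and $\delta$ to sheaves through $\kappa$. If $\FF$ has finite length and support in $\UU$, then $\delta(\FF)=0$. Put $\|\FF\|:=\sum_{i,j\in\{0,1\}}h^i(\FF(-j))$. For $\FF'\subset\FF$, inequality \eqref{morph} gives
\begin{equation}\label{sheaf}
\rho(\FF,\FF/\FF')\le\|\FF'\|\ ,\qquad \rho(\FF',\FF)\le2\len(\FF/\FF')\ .
\end{equation}

\begin{lemma}\label{dist}
$d(X,Y)\le12\,\delta(\kappa(X,Y))$.
\end{lemma}

\begin{proof}
Let $(X',Y')$ be a commuting pair on $V'$ at distance $e$. Then $|\dim V'-n|\le e$. Adding copies of the pair $(1,1)$, or passing to an invariant subspace, we may assume that $\dim V'=n$ and that the distance is at most $3e$. Extend the isomorphism of compressions to isomorphisms $g_{-1},g_0:V\to V'$. Then $g_0X-X'g_{-1}$, $\,g_0Y-Y'g_{-1}$ and $g_0-g_{-1}$ have rank at most $3e$. So $X-g_{-1}^{-1}X'g_{-1}$ and $Y-g_{-1}^{-1}Y'g_{-1}$ have rank at most $6e$.
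\end{proof}

\subsection{Main theorem}\label{main}
We can now state the upper bound.

\begin{theorem}\label{upper}
There is an absolute constant $C$ with the following property. If $1\le r\le n$ and $X,Y$ are $n\times n$ matrices with $\rk[X,Y]\le r$, then there are commuting $n\times n$ matrices $X',Y'$ such that
$$
\rk(X-X')+\rk(Y-Y')\le C\,n^{2/3}r^{1/3}\log(2n/r)\ .
$$
If $X$ and $Y$ are invertible, then $X'$ and $Y'$ can be taken invertible.
\end{theorem}

The proof has two ingredients. The first is a classical observation on spaces of linear maps (see \cite{A,F}).

\begin{lemma}\label{amitsur}
Let $\phi_v:E\to E'$ be linear maps of finite-dimensional spaces, depending linearly on $v\in K$. If no $\phi_v$ is injective, there are $v_0\in K$ and $0\ne q\in E$ such that $\phi_v(q)\in\phi_{v_0}(E)$ for all $v\in K$.
\end{lemma}

\begin{proof}
Let $\phi_{v_0}$ have maximal rank $h$. Choose $0\neq q\in\Ker\phi_{v_0}$, and choose $q_1,\dots,q_h$ with independent images. For every $\lambda\in k$, the images of $q_1,\dots,q_h,q$ under $\phi_{v_0+\lambda v}$ have zero exterior product. The last image is $\lambda\phi_v(q)$. Divide by $\lambda$ and put $\lambda=0$.
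\end{proof}

The second ingredient concerns sheaves on curves. Let $p$ be a nonzero form, and assume that no component of $\{p=0\}$ lies in $H$. We call a coherent sheaf $\FF$ on $\PP^2$ \emph{$p$-admissible} if

(A1) it has a subsheaf $\FF_0$ of finite colength such that $p\FF_0=0$ and $H^1(\FF_0(-\deg p))=0$;

(A2) it has no nonzero subsheaf of finite length supported on $H$;

(A3) its stalk at the generic point of each component of $\{p=0\}$ is generated by $r$ elements.

\noindent
A $1$-admissible sheaf has finite length and support in $\UU$.

\begin{proposition}\label{remove}
Let $p=\pi^sp'$, where $\pi$ is irreducible of degree $c$ and does not divide $p'$, and let $\deg p\le m$. For every $p$-admissible sheaf $\FF$ there is a $p'$-admissible sheaf $\FF'$ such that
$$
h^0(\FF')\le h^0(\FF)+O(rscm)\ ,\qquad \delta(\FF)\le\delta(\FF')+O(rscm\,\nu)\ ,
$$
where $\nu:=\log(2+m+h^0(\FF)/r)$.
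\end{proposition}

We prove this in Section~\ref{curves}.

\medskip
\noindent{\sl Proof of Theorem~\ref{upper}.}
Let $m$ be the least power of $2$ with $rm^3\ge n$. Put $\Delta:=rm^2$ and $K:=K_{3m}$. Then $n\le\Delta m$, and $K$ has codimension at most $6\Delta$. By Lemma~\ref{dist}, it suffices to show that $\delta(\kappa(X,Y))=O(\Delta\log2m)$.

\emph{The curve.} For $q\in A_{\le2m}$ let $N(q):=\{v\in K:qv=0\}$. Choose a nonzero $p\in A_{\le2m}$ maximizing $\dim N(p)-\Delta\deg p$. Comparison with $1$ gives $\deg p\le m$. Comparison with $qp$ gives
\begin{equation}\label{dense}
\dim(qp)K\ \ge\ \dim pK-\Delta\deg q\qquad\text{for }0\ne q\in A_{\le m}\ .
\end{equation}
In the invertible case $p$ is not divisible by $x$ or $y$, since removing such a factor does not change $N(p)$. So no component of the curve $D$ of $p$ lies in $H$.

Take $\GG$ from Lemma~\ref{monad}. Then $N(p)=\Gamma(\GG(-3m))$. Let $\FF$ be the image of
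$$
N(p)\otimes\OO_D(2m)\to\GG(-m)\ .
$$
Since $H^1(\OO_D(j))=0$ for $j\ge\deg p-2$, the sheaf $\FF$ satisfies (A1) with $\FF_0=\FF$, for the homogenization of $p$. It satisfies (A2) and (A3) because it is a subsheaf of $\GG(-m)$. Moreover, $\kappa(\FF)$ is a submodule of $\kappa(X,Y)$. Both its components contain $N(p)$, lie in $K_m$, and are killed by $p$.

Apply Proposition~\ref{remove} to the components of $D$ in turn. The numbers $sc$ add up to $\deg p\le m$. So $h^0$ remains $O(rm^3)$ throughout, and we obtain
\begin{equation}\label{curvepart}
\delta(\FF)=O(\Delta\log2m)\ .
\end{equation}

\emph{The tiles.} We choose vectors $v_i\in K$ and integers $a_i$ so that the map
\begin{equation}\label{tiles}
\textstyle\bigoplus_iA_{\le a_i}\to V\ ,\qquad(q_i)\mapsto\sum_i(q_ip)v_i\ ,
\end{equation}
is injective. For $a=m,m/2,\dots,1$ in turn, we add pairs $(v_i,a_i)$ with $a_i=a$ as long as possible. At any moment let $\Theta:=\sum_iA_{\le a_i}v_i\subset K_{2m}$. By Lemma~\ref{monad}$(a)$, this sum is direct, $p$ is injective on $\Theta$, and $p\Theta$ is the image of \eqref{tiles}. Put $u:=\dim pK-\dim\Theta$. Initially $u\le\Delta m$. We always have $u\ge-6\Delta$, since $p\Theta\subset pK_{2m}$.

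When the stage $a$ ends, none of the maps $A_{\le a}\to V/p\Theta$, $\,q\mapsto(qp)v$, with $v\in K$, is injective. Lemma~\ref{amitsur} gives a nonzero $q\in A_{\le a}$ with $\dim(qp)K\le\dim\Theta+3a^2$. By \eqref{dense},
$$
u\le\Delta a+3a^2\le4\Delta a\ .
$$
Consequently, the tiles added at the stage $a$ have total dimension at most $8\Delta a+6\Delta\le14\Delta a$. Each has dimension at least $a(a+1)/2$, so together they contribute at most $28\Delta$ to $\sum_i(a_i+1)$. At the end we have
$$
\textstyle\sum_i(a_i+1)=O(\Delta\log2m)\ ,\qquad\dim N(p)+\dim\Theta\ge n-10\Delta\ .
$$

The vectors $v_i$ and the inclusion of $\kappa(\FF)$ define a morphism
$$
\textstyle\kappa(\FF)\oplus\bigoplus_i\kappa(\OO(a_i))\to\kappa(X,Y)\ .
$$
It is injective, because $p$ kills $\Gamma(\FF)$ and is injective on $\Theta$. Its cokernel has dimension $O(\Delta\log2m)$. Finally, let $\mathfrak m$ be the ideal of the point $(1,1)$. Then $\kappa(\OO(a))$ embeds in the module of the commuting pair $A/\mathfrak m^{a+1}$ with codimension $a+1$, so $\delta(\OO(a))\le a+1$. The theorem now follows from \eqref{morph} and \eqref{curvepart}.
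\qed

\section{Sheaves on Multiple Curves}\label{curves}

In this section we prove Proposition~\ref{remove}. Let $C$ be the integral curve $\{\pi=0\}$, with generic point $\eta$. A sheaf or module is called \emph{pure} if it has no nonzero subobject of finite length. All our sheaves have support of dimension at most one. So $H^1$ is right exact, and $H^1(\mathcal E)$ surjects onto $H^1(\mathcal E')$ whenever $\mathcal E\to\mathcal E'$ has cokernel of finite length. In particular, $H^1(\mathcal E(1))$ is a quotient of $H^1(\mathcal E)$. Note also that $rs^2c^2\le rscm$.

\subsection{Jordan blocks}
For a $k[t]$-module $M$, write $M[t^\ell]$ for the kernel of $t^\ell$, and put
$$
\Lambda_\ell M:=t^{\ell-1}M[t^\ell]\ ,\qquad\Phi_\ell M:=\Lambda_\ell M/\Lambda_{\ell+1}M\ .
$$
Thus $\Phi_\ell M$ is the multiplicity space of the Jordan blocks of size $\ell$.

\begin{lemma}\label{jordan}
Let $f$ be a map of $k[t]$-modules killed by $t^s$. If every $\Phi_\ell f$ is injective, then $f$ is injective, and $\dim\Coker f=\sum_\ell\ell\dim\Coker\Phi_\ell f$.
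\end{lemma}

\begin{proof}
We have $M[t^j]/M[t^{j-1}]\cong\Lambda_jM$, and $\Lambda_jM$ is filtered by the $\Phi_\ell M$ with $\ell\ge j$. So $M$ has a finite functorial filtration in which $\Phi_\ell M$ occurs $\ell$ times.
\end{proof}

\subsection{A pencil of curves}
We first make the normal bundle of $C$ trivial. Near all but finitely many points of $C$, the sheaf $\FF$ is a direct sum of at most $r$ sheaves $\OO/\pi^\ell$ with $\ell\le s$. A general form $\pi'$ of degree $c$ cuts $C$ transversally in $c^2$ such points, all in $\UU$. Let $\sigma:\mathbb S\to\PP^2$ be their blow-up. Then $t:=\pi/\pi'$ is a morphism $\mathbb S\to\PP^1$, whose fibre over $0$ is a copy of $C$.

Let $\OO_\ell$ be the structure sheaf of $C_\ell:=\{t^\ell=0\}$. Twists on $\mathbb S$ are by $\sigma^*\OO(1)$. The scheme $C_\ell$ is a plane curve of degree $c$ over $k[t]/t^\ell$. Its dualizing sheaf is therefore $\omega_\ell=\OO_\ell(c-3)$, and $H^i(\OO_\ell(j))$ is a free $k[t]/t^\ell$-module with reduction $H^i(\OO_C(j))$. In particular,
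\begin{equation}\label{small}
\|\OO_\ell\|,\ \|\OO_\ell(-2)\|,\ \|\omega_\ell\|\ =\ O(\ell c^2)\ ,\qquad H^1(\omega_\ell(1))=0\ ,
\end{equation}
and $H^0(\omega_\ell)$ has at most $c^2$ generators over $k[t]$.

Near each blown-up point, replace the summands $\OO/\pi^\ell$ of $\FF$ by $\OO_\ell$. This gives a sheaf $\FF^\sharp$ on $\mathbb S$. A summand has colength $\binom{\ell}{2}$ in its replacement, so $\FF\subset\sigma_*\FF^\sharp$ has colength at most $rs^2c^2$. The map $\sigma$ is finite on the supports of all sheaves considered below, and we use $\sigma_*$ to regard them as sheaves on $\PP^2$. We write $\mathcal E[t^\ell]$ for $\mathcal{H}om(\OO_\ell,\mathcal E)$.

The sheaf $\FF^\sharp[t^s]$ contains the image of $p':\FF_0(-\deg p')\to\FF_0$ with finite colength. By (A1),
\begin{equation}\label{top}
H^1(\FF^\sharp[t^s])=0\ .
\end{equation}

\subsection{An extension}
The smaller kernels $\FF^\sharp[t^\ell]$ can have very large $H^1$. We correct this by extending $\FF^\sharp$ by the sheaf
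$$
\textstyle\ZZ:=\bigoplus_{\ell=1}^s\omega_\ell^{\oplus r}\ ,\qquad\|\ZZ\|=O(rs^2c^2)\ .
$$

\begin{lemma}\label{extension}
There are an extension $0\to\ZZ\to\tF\to\FF^\sharp\to0$ and a sheaf $\hF\supset\tF$ such that

$(a)$ the stalk $\hF_\eta=\tF_\eta$ is killed by $t^s$;

$(b)$ $\hF/\tF$ has length at most $rs^2c^2$ and support in $C\setminus H$;

$(c)$ $H^1(\hF[t^\ell](1))=0$ for $1\le\ell\le s$.
\end{lemma}

\begin{proof}
An extension of $\FF^\sharp$ by $\omega_\ell$ has a connecting map $\FF^\sharp[t^\ell]\to\omega_\ell$ for multiplication by $t^\ell$. Every homomorphism $\FF^\sharp[t^\ell]\to\omega_\ell$ arises in this way. Indeed,
$$
\Ext^1_{\mathbb S}(\FF^\sharp,\omega_\ell)=\Ext^1_{C_\ell}(\FF^\sharp\otimes^{\mathbf L}\OO_\ell,\,\omega_\ell)\ .
$$
The complex on the right has cohomology $\FF^\sharp[t^\ell]$ in degree $-1$ and $\FF^\sharp\otimes\OO_\ell$ in degree $0$. The obstruction thus lies in $\Ext^2_{C_\ell}(\FF^\sharp\otimes\OO_\ell,\omega_\ell)$, which vanishes by Serre duality.

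Let $\mathcal N_\ell\subset\FF^\sharp[t^\ell]$ be the common kernel of all homomorphisms to $\omega_\ell$. The germs of these homomorphisms at $\eta$ span a module over the discrete valuation ring $\OO_{\mathbb S,\eta}$. By (A3), this module is generated by $r$ of them. Since $\omega_\ell$ is pure, these $r$ homomorphisms already have common kernel $\mathcal N_\ell$. Realize them as connecting maps, for each $\ell\le s$, and let $\tF$ be the resulting extension by $\ZZ$.

Each summand of $\ZZ/t^\ell\ZZ$ embeds in $\omega_\ell$. So the full connecting map $\FF^\sharp[t^\ell]\to\ZZ/t^\ell\ZZ$ has kernel exactly $\mathcal N_\ell$, and we get exact sequences
\begin{equation}\label{kernels}
0\to\ZZ[t^\ell]\to\tF[t^\ell]\to\mathcal N_\ell\to0\ .
\end{equation}
By \eqref{top} and duality, $\mathcal N_s=\FF^\sharp[t^s]$. This proves $(a)$.

Put $\mathcal I:=\FF^\sharp[t^\ell]/\mathcal N_\ell\subset\omega_\ell^{\oplus r}$. Every homomorphism from $\FF^\sharp[t^\ell]$ to $\omega_\ell$ factors through $\mathcal I$. By duality, $H^1(\FF^\sharp[t^\ell])\to H^1(\mathcal I)$ is injective. Hence $H^1(\mathcal N_\ell)$ is a quotient of $H^0(\mathcal I)\subset H^0(\omega_\ell)^{\oplus r}$, and has at most $rc^2$ generators over $k[t]$. By \eqref{small} and \eqref{kernels}, the same is true of $H^1(\tF[t^\ell](1))$. Dually, the space
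$$
E_\ell:=\{\phi\in\Hom(\tF[t^\ell](1),\omega_\ell)\ :\ t\phi=0\}
$$
has dimension at most $rc^2$.

Suppose that $0\ne\phi\in E_\ell$. Take a general point of $C$, with local coordinates $(t,w)$. There $\tF$ is pure, and some local section $g$ of $\tF[t^\ell]$ is sent by $\phi$ to a generator of $t^{\ell-1}\omega_\ell$. Adjoin $w^{-1}g$ to $\tF$ at this point. The quotient of the new sheaf by the old is cyclic and killed by $w$ and $t^\ell$, so it has length at most $\ell$. All the spaces $E_j$ can only shrink, and $E_\ell$ does shrink, because $\phi$ does not extend. After at most $rc^2$ such steps for each $\ell$, all $E_\ell$ vanish. The resulting sheaf $\hF$ satisfies $(b)$ and $(c)$.
\end{proof}

\subsection{Removing the component}\label{removal}
By Lemma~\ref{extension}$(c)$, the sheaf $\sigma_*\hF[t^\ell]$ on $\PP^2$ is $2$-regular. So its second twist is generated by global sections \cite[Lecture~14]{M}. For each $\ell$, choose sections $g$ of $\hF[t^\ell](2)$ such that the elements $t^{\ell-1}g$ give a basis of $\Phi_\ell\hF_\eta$ over $k(C)$. They define a map
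$$
\textstyle\KK:=\bigoplus_{\ell=1}^s\OO_\ell(-2)^{\oplus b_\ell}\to\hF\ .
$$
By Lemma~\ref{jordan}, it is an isomorphism at $\eta$. It is then injective, since $\KK$ is pure. The sum $\sum_\ell\ell b_\ell$ is the length of $\hF_\eta$, which is at most $2rs^2$. Thus $\|\KK\|=O(rs^2c^2)$.

The quotient $\hF/\KK$ vanishes at $\eta$, but it may have a large subsheaf of finite length on $\Sigma:=C\cap H$. We split this subsheaf off. Work over the semilocal ring of $\mathbb S$ at the finite set $\Sigma$, and trivialize $\OO(1)$ there by a linear form. Let $F,\mathsf Z,\mathsf K$ be the stalks of $\hF,\ZZ,\KK$. By (A2), $F/\mathsf Z$ and $F$ are pure. Put
$$
F_1:=F[t^s]\ ,\qquad F_2:=t^sF\ .
$$
By Lemma~\ref{extension}$(a)$, $F_2$ is supported on $\{p'=0\}$. So $t$ is injective on $F_2$, and $F_1\cap F_2=0$. Multiplication by $t^s$ identifies $F/(F_1\oplus F_2)$ with $F_2/t^sF_2$. By (A3) and B\'ezout's theorem, this module has length at most $sc\cdot r\deg p'\le rscm$.

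Let $\FF^\circ\subset\hF$ be the subsheaf that has stalk $F_1\oplus F_2$ and equals $\hF$ away from $\Sigma$. It contains $\KK$, and
$$
\FF^\circ/\KK=T\oplus\FF'\ ,
$$
where $T:=F_1/\mathsf K$ has finite length and $\FF'$ has stalk $F_2$ on $\Sigma$. We apply \eqref{sheaf} along the chain $\FF,\,\FF^\sharp,\,\tF,\,\hF,\,\FF^\circ,\,\FF^\circ/\KK$ and obtain
\begin{equation}\label{chain}
\rho(\FF,\,T\oplus\FF')=O(rscm)\ .
\end{equation}
In particular, $\len T+h^0(\FF')\le h^0(\FF)+O(rscm)$.

Let us check that $\FF'$ is $p'$-admissible. It agrees with $\FF$ away from $C$, it vanishes at $\eta$, and its stalk on $\Sigma$ is pure. This gives (A2) and (A3). Since $\pi^s$ kills $\ZZ$, multiplication by $\pi^s$ on $\tF$ induces a map $\FF_0(-sc)\to\FF^\circ$. This map is killed by $p'$. Indeed, $p$ sends the preimage of $\FF_0$ in $\tF$ to a subsheaf of a twist of the pure sheaf $\ZZ$, and that subsheaf vanishes at $\eta$. Let $\FF'_0$ be the image of $\FF_0(-sc)$ in $\FF'$. It has finite colength and is killed by $p'$. Also $H^1(\FF_0'(-\deg p'))$ is a quotient of $H^1(\FF_0(-\deg p))=0$. This gives (A1).

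\subsection{Points on the boundary}
In view of \eqref{chain}, the next lemma finishes the proof of Proposition~\ref{remove}.

\begin{lemma}\label{boundary}
$\delta(T)=O(rs^2c^2\nu)$.
\end{lemma}

\begin{proof}
Let $\mathsf O$ be the semilocal ring of $C$ at $\Sigma$. The map $\Phi_\ell\mathsf K=\mathsf O^{\oplus b_\ell}\to\Phi_\ell F_1$ is an isomorphism at $\eta$. So it is injective, with a cokernel $N_\ell$ of finite length. By Lemma~\ref{jordan}, $\dim N_\ell\le\len T$.

The $\mathsf O$-module $N_\ell$ is a quotient of $P:=\Lambda_\ell F_1/\Lambda_{\ell+1}\mathsf Z$. We claim that $P$ is torsion-free of rank at most $2r$. It embeds in $F_1[t]/\Lambda_{\ell+1}\mathsf Z$. The latter is an extension of a submodule of the pure module $F/\mathsf Z$ by the free $\mathsf O$-module $\mathsf Z[t]/\Lambda_{\ell+1}\mathsf Z$. So $P$ is torsion-free. The rank of $\Lambda_\ell F_1$ is the number of generators of $t^{\ell-1}\hF_\eta$. Since $t^{\ell-1}\hF_\eta/t^{\ell-1}\ZZ_\eta$ is a quotient of $\FF_\eta$, this rank exceeds that of $\Lambda_\ell\mathsf Z$ by at most $r$. As $\Phi_\ell\mathsf Z$ has rank $r$, the claim follows. It implies that
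\begin{equation}\label{few}
\dim N_\ell/qN_\ell\le\dim P/qP\le2rec\qquad\text{for }0\ne q\in\Gamma(\OO_C(e))\ .
\end{equation}

We now tile $N_\ell$. Suppose that a subspace $B\subset N_\ell$ of codimension $u>4rc^2$ has been constructed. Let $e$ be the largest integer with $4rec<u$. Then $e\ge c$ and $ec\ge u/8r$. By Riemann--Roch and the bound $h^0\le\deg+1$,
$$
ec/2\le h^0(\OO_C(e))\le ec+1\ .
$$
For some $v\in N_\ell$, the map $\Gamma(\OO_C(e))\to N_\ell/B$, $\,q\mapsto qv$, is injective. Otherwise Lemma~\ref{amitsur} and \eqref{few} would give $u\le2rec+ec+1\le4rec$. Adding $\Gamma(\OO_C(e))v$ to $B$ decreases $u$ by at least $u/16r$. Starting from $B=0$, we obtain after $O(r\nu)$ steps an injection
$$
\textstyle\bigoplus_i\Gamma(\OO_C(e_{\ell i}))\to N_\ell\ ,\qquad(q_i)\mapsto\sum_iq_iv_{\ell i}\ ,
$$
whose cokernel has dimension at most $4rc^2$.

Represent $v_{\ell i}$ by $t^{\ell-1}g_{\ell i}$ with $g_{\ell i}\in F_1[t^\ell]$, and put $\mathcal P:=\bigoplus_{\ell,i}\OO_\ell(e_{\ell i})$. The elements $g_{\ell i}$ define a $k[t]$-linear map $\mathsf K\oplus\Gamma(\mathcal P)\to F_1$. Recall that $\Gamma(\OO_\ell(e))$ is free over $k[t]/t^\ell$, with reduction $\Gamma(\OO_C(e))$. So our map is injective on each $\Phi_\ell$, with cokernel of dimension at most $4rc^2$. By Lemma~\ref{jordan}, the induced map of sheaves $\mathcal P\to T$ is injective on global sections, with cokernel of dimension $O(rs^2c^2)$.

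Multiplication by our linear form embeds $\Gamma(\mathcal P(-1))$ in $\Gamma(\mathcal P)$ with codimension at most $\sum_{\ell,i}\ell c$. Hence $\rho(\mathcal P,T)=O(rs^2c^2\nu)$ by \eqref{morph}.

Finally, a form of degree $e$ with no zeros on $\Sigma$ embeds $\OO_\ell$ in $\OO_\ell(e)$. The quotient has finite length and is supported over $\UU$. Thus $\delta(\OO_\ell(e))\le\|\OO_\ell\|=O(\ell c^2)$. Summing over the $O(r\nu)$ summands for each $\ell$ gives $\delta(\mathcal P)=O(rs^2c^2\nu)$.
\end{proof}

\section{Optimality of the Exponent}

\subsection{The matrices}
Fix $s$ divisible by $4$. Let $W$ be the direct sum of the $2s$ nonzero terms of the chain
$$
\frac{k[x]}{(x^{s})}\to\frac{k[x]}{(x^{2s})}\to\dots\to\frac{k[x]}{(x^{s^2})}\xrightarrow{\ \iota\ }\frac{k[x]}{((x-1)^{s^2})}\to\dots\to\frac{k[x]}{((x-1)^{s})}\to0\ .
$$
The arrows before $\iota$ are multiplication by $x^s$, and those after it are the projections. The map $\iota$ is the identity on polynomials of degree less than $s^2$. Let $X$ act on $W$ as multiplication by $x$, and let $Y$ act by the arrows. Every arrow except $\iota$ commutes with $X$, and $\iota$ does so on polynomials of degree less than $s^2-1$. Hence
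$$
\dim W=s^2(s+1)\ ,\qquad\rk[X,Y]\le1\ ,\qquad\dim\Coker Y=s^2\ .
$$

The left half of the chain is a quotient $\bar W$ of $W$ on which $X$ and $Y$ commute. For $j<s$ we have
\begin{equation}\label{layers}
y^j\bar W/y^{j+1}\bar W\cong(k[x]/(x^s))^{\oplus(s-j)}\ .
\end{equation}
The dual of the right half is a quotient of the transposed pair. It satisfies \eqref{layers} with $(x-1)^s$ in place of $x^s$.

\subsection{Eigenvalues on the cokernel}
For a commuting pair, $X'$ has the same characteristic polynomial on $\Ker Y'$ and on $\Coker Y'$. In our example, $X$ has the eigenvalue $0$ on the cokernel and the eigenvalue $1$ on the kernel. We will show that a small perturbation cannot remove this mismatch.

We need one fact about pencils. Let $\mathbb F$ be a field, and let $P_0,P_1:E\to E'$ be linear maps of finite-dimensional $\mathbb F$-spaces. Then
\begin{equation}\label{pencil}
\begin{array}{c}
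\text{the torsion submodule of }\Coker\big(P_0+\xi P_1:E[\xi]\to E'[\xi]\big)\\
\text{lies in the image of }E'\ .
\end{array}
\end{equation}
Indeed, by Kronecker's normal form \cite[Chapter~XII]{G}, an indecomposable pencil either has cokernel $0$ or $\mathbb F[\xi]$, or has the form $\xi-P$.

\begin{lemma}\label{eigen}
Let $(X,Y)$ be a pair on $V$. Let $\bar V$ be a quotient on which $X$ and $Y$ commute and $Y$ is nilpotent, and suppose that
$$
y^j\bar V/y^{j+1}\bar V\cong\big(k[x]/((x-a)^s)\big)^{\oplus h}\ .
$$
Let $(X',Y')$ be a commuting pair with $\rk(X-X')+\rk(Y-Y')\le d$. Then $a$ is an eigenvalue of $X'$ on $\Coker Y'$ of algebraic multiplicity at least $hs-2d-sd/(j+1)$.
\end{lemma}

\begin{proof}
The subspace $U:=\Ker(X-X')\cap\Ker(Y-Y')$ has codimension at most $d$. Let $\MM$ be the $A$-module generated by $V$ with relations $xu=Xu$ and $yu=Yu$ for $u\in U$. It maps onto $\bar V$. It also maps onto the $A$-module $V'$ defined by $(X',Y')$. Let $\mathcal T\subset\MM$ consist of the elements killed by a power of $y$. Let $\LL$ be the image of $y^j\mathcal T$ in $\MM/y^{j+1}\MM$. It is a finitely generated $k[x]$-module killed by $y$.

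First we bound the rank of $\LL$. Over $k(x)$, the relations $xu=Xu$ cut the space of generators down to dimension at most $d$. The remaining relations form a pencil in $y$. By \eqref{pencil}, $\,k(x)\otimes\mathcal T$ has dimension at most $d$. It therefore has at most $d/(j+1)$ Jordan blocks of size greater than $j$. So $\LL$ has rank at most $d/(j+1)$.

Next we show that $\LL$ has much torsion. Let $V_0$ be the generalized kernel of $Y$; it maps onto $\bar V$. Put
$$
U_0:=\{v\in V_0\ :\ Y^iv\in U\text{ for all }i\ge0\}\ .
$$
The dual of $V_0/U_0$ is generated by $d$ functionals over $k[y]$. So $V_0/U_0$ has at most $d$ Jordan blocks, and $\dim V_0/(U_0+YV_0)\le d$. The map $U_0\to\MM$ is $k[y]$-linear, so it lands in $\mathcal T$. It follows that $\LL\to y^j\bar V/y^{j+1}\bar V$ has cokernel of dimension at most $d$. A free summand $k[x]$ of $\LL$ has image of dimension at most $s$. Hence the $(x-a)$-primary torsion $\LL_a$ of $\LL$ satisfies
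$$
\dim\LL_a\ge hs-d-sd/(j+1)\ .
$$

Finally we map $\LL_a$ to $V'$. As a $k[x]$-module, $\MM/y^{j+1}\MM$ is the cokernel of a pencil in $x$ with space of generators $V\otimes k[y]/(y^{j+1})$. By \eqref{pencil}, $\LL_a$ lies in the image $B$ of this space. The kernel of $B\to V'/y^{j+1}V'$ is generated over $k[y]$ by the elements $yv-Y'v$ with $v\in V$, and these vanish for $v\in U$. So this kernel has at most $d$ generators, and its subspace killed by $y$ has dimension at most $d$. Thus $\LL_a\to y^jV'/y^{j+1}V'$ has kernel of dimension at most $d$. The target is a quotient of $\Coker Y'$, and the lemma follows.
\end{proof}

\begin{theorem}\label{lower}
There is an absolute constant $c_0>0$ with the following property. For all $r\ge1$ and $n\ge80r$ there are invertible $n\times n$ matrices $X,Y$ with $\rk[X,Y]\le r$ such that every commuting pair $(X',Y')$ satisfies
$$
\rk(X-X')+\rk(Y-Y')\ge c_0\,n^{2/3}r^{1/3}\ .
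$$
\end{theorem}

\begin{proof}
Let $s$ be the largest multiple of $4$ with $rs^2(s+1)\le n$. Take the direct sum of $r$ copies of $W$ and a pair of identity matrices, of total size $n$. Let $(X',Y')$ be a commuting pair at distance $d$.

Apply Lemma~\ref{eigen} with $j=s/4-1$ and $h=r(s-j)$, using \eqref{layers}. The eigenvalue $0$ of $X'$ on $\Coker Y'$ has multiplicity at least $\frac34rs^2-6d$. The same lemma for the transposed pairs gives this bound for the eigenvalue $1$ on $\Ker Y'$, and hence on $\Coker Y'$. But $\dim\Coker Y'\le rs^2+d$. So
$$
\tfrac32rs^2-12d\le rs^2+d\ ,\qquad\text{that is,}\qquad d\ge rs^2/26\ .
$$
Since $s$ is bounded below by a constant multiple of $(n/r)^{1/3}$, this is the required estimate. Adding suitable scalars to $X$ and $Y$ makes them invertible, and changes neither the commutator nor the distance to the set of commuting pairs.
\end{proof}

Theorems~\ref{upper} and~\ref{lower}, applied with $r=\lfloor\varepsilon n\rfloor$, give the result announced in the Introduction.

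\begin{theorem}
Let $\vartheta(\varepsilon)$ be the supremum of $d(X,Y)/n$ over all $n$ and all pairs of $n\times n$ matrices with $\rk[X,Y]\le\varepsilon n$. There are absolute constants $c_1,C_1>0$ such that
$$
c_1\,\varepsilon^{1/3}\ \le\ \vartheta(\varepsilon)\ \le\ C_1\,\varepsilon^{1/3}\log(1/\varepsilon)\qquad\text{for }0<\varepsilon\le1/80\ .
$$
This holds both for arbitrary and for invertible matrices. In particular, $k[x,y]$ and $\mathbb Z^2$ are rank-stable in the sense of \cite{BBG}, with every H\"older exponent less than $1/3$ and with none greater than $1/3$.
\end{theorem}

\begin{remark}
The exponent comes from balancing two costs. Tiles of degree $m$ cost about $n/m$. A multiple curve of degree $m$ costs about $rm^2$, because each of its Jordan block sizes $\ell\le m$ needs $r$ corrections of rank about $\ell$. The logarithm enters only through the two tiling arguments, in the proofs of Theorem~\ref{upper} and Lemma~\ref{boundary}.
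\end{remark}

\end{document}
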